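\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{proposition}{Proposition}
\numberwithin{proposition}{section}
\newtheorem{corollary}{Corollary}
\numberwithin{corollary}{section}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{remark}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lhex}{L_{\mathrm{hex}}}
\newcommand{\Ldod}{L_{\mathrm{dod}}}

\title{Closed hyperbolic Lagrangians in abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every polarized abelian threefold contains smooth, closed, embedded Lagrangian submanifolds of Maslov class zero which are hyperbolic $3$-manifolds, and that their volumes are unbounded. The basic example is an explicit smoothing of a cube complex in a product of three copies of the graph $K_{3,3}$, each drawn on an elliptic curve. The least possible first Betti number of such a Lagrangian is six. We also show that a product of three closed symplectic surfaces contains a hyperbolic Lagrangian if and only if no factor is a sphere. A second example, tiled by right-angled dodecahedra, descends to the product of a K3 surface with an elliptic curve.
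\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The geometry of a symplectic manifold restricts the topology of its Lagrangian submanifolds, and negative curvature is especially hard to accommodate. A theorem of Viterbo and Eliashberg~\cite[Theorem 1.7.5]{EGH} says that a uniruled K\"ahler manifold of complex dimension at least $3$ contains no closed embedded Lagrangian admitting a metric of negative sectional curvature. In particular there is no such Lagrangian in $\C^3$ or in $T^*T^3$. Calabi--Yau threefolds are the first case that this theorem does not reach. Here mirror symmetry suggests that hyperbolic Lagrangians exist: Jockers, Morrison and Walcher proposed that their arithmetic accounts for the number fields which appear in open Gromov--Witten theory (see~\cite{Walcher,Haney2}).

Tropical geometry is a natural place to look for them, but Lagrangian lifts of trivalent tropical curves are graph manifolds~\cite{Mikhalkin,MakRuddat}. Haney~\cite{Haney} discovered that a $4$-valent vertex lifts to a Lagrangian in $T^*T^3$ whose smooth locus is a cusped hyperbolic manifold, and he later transplanted it to the quintic~\cite{Haney2}. His lift is noncompact and has a conical singular point. Its three smoothings are exactly the non-hyperbolic Dehn fillings of the corresponding cusp.

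We show that once the base of the flat torus fibration is made compact, neither ends nor singularities are needed. Throughout, a \emph{hyperbolic Lagrangian} is a smooth, closed, connected, embedded Lagrangian submanifold which admits a metric of constant curvature $-1$, and its volume is the volume of that metric. A polarized abelian threefold carries the translation-invariant symplectic form given by its polarization.

\begin{theorem}\label{main}
Every polarized abelian threefold $A$ contains orientable hyperbolic Lagrangians of arbitrarily large volume. They have Maslov class zero and are nonzero in $H_3(A;\Q)$.
\end{theorem}

This applies in particular to the standard symplectic torus $\R^6/\Z^6$. The usual sources of Lagrangians are of little help there. A torus contains no Lagrangian spheres, it has no singular SYZ fibers on which a tropical curve could end, and the real locus of an abelian variety is a union of tori.

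The Lagrangians of Theorem~\ref{main} are covers of one example, which is easy to write down. Let $\Gamma=K_{3,3}$, with its three black vertices and its three white vertices each labeled by $\Z/3$. Write $[a,b]$ for the edge joining the black vertex $a$ to the white vertex $b$, and set
\begin{equation}\label{defY}
Y=\bigcup\, [a_1,b_1]\times[a_2,b_2]\times[a_3,b_3]\subset\Gamma^3,
\qquad a_2\neq b_1,\quad a_3\neq b_2,\quad a_1\neq b_3 .
\end{equation}
The graph $\Gamma$ embeds in the hexagonal elliptic curve $E$ as the $1$-skeleton of a tiling by three regular hexagons.

\begin{theorem}\label{example}
The complex $Y$ is a closed orientable hyperbolic $3$-manifold. Every neighborhood of $Y$ in $E^3$ contains a smooth embedded Lagrangian $\Lhex$ homeomorphic to $Y$. It has Maslov class zero, it is nonzero in $H_3(E^3;\Q)$, and $\pi_1(\Lhex)\to\pi_1(E^3)$ is surjective.
\end{theorem}

For products of curves we obtain a converse to the theorem of Viterbo and Eliashberg.

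\begin{corollary}\label{curves}
Let $C_1,C_2,C_3$ be closed connected surfaces with area forms. Then $C_1\times C_2\times C_3$ contains a hyperbolic Lagrangian if and only if no $C_j$ is a sphere.
\end{corollary}

A quotient of $\Lhex$ is homologically as small as possible. Like a curve in its Jacobian, it is embedded by the periods of its own closed $1$-forms.

\begin{theorem}\label{sharp}
If $L$ is a hyperbolic Lagrangian in a polarized abelian threefold $A$, then $H_1(L;\Q)\to H_1(A;\Q)$ is surjective. There is an example for which this map is an isomorphism.
\end{theorem}

Replacing the hexagonal tiling by the square one gives a second example. Taking quotients of the two examples then reaches the other holonomy groups of Calabi--Yau threefolds.

\begin{theorem}\label{kummer}
The torus $(\C/2\Z[i])^3$ contains a hyperbolic Lagrangian of Maslov class zero which is tiled by regular right-angled dodecahedra. For suitable K\"ahler forms, there are hyperbolic Lagrangians of Maslov class zero in the product of a Kummer K3 surface with an elliptic curve, and in Beauville's rigid Calabi--Yau threefold, the crepant resolution of $E^3/(\Z/3)$.
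\end{theorem}

\begin{remark}
The topological ingredients have precedents. The space~\eqref{defY} is a variant of Abrams's discretized configuration spaces of graphs; he observed that two points on $K_{3,3}$ give a closed surface~\cite{Abrams}. Brady~\cite{Brady} obtained hyperbolic groups by branching a product of three graphs along three skew families of lines. The hyperbolic structures below are those of the Borromean orbifolds~\cite{HLM}. Our contribution is to fit such manifolds into a product of three graphs drawn on \emph{tori}, with cyclic orders at the vertices that permit a Lagrangian smoothing.
\end{remark}

\begin{remark}
We do not prove that these Lagrangians can be made special. The construction is also particular to dimension three: the analogue of~\eqref{defY} with $n\geq4$ factors contains $\pi_1$-injective $2$-tori.
\end{remark}

The article is organized as follows. Section~\ref{smoothing} gives a local condition under which a cube complex in a product of planar graphs can be rounded to a hyperbolic Lagrangian. In Section~\ref{hex} we verify this condition for $Y$, compute its homology, and prove Theorem~\ref{example}. Theorem~\ref{main}, Corollary~\ref{curves} and Theorem~\ref{sharp} are deduced in Section~\ref{abelian}. Theorem~\ref{kummer} is proved in Section~\ref{dod}.

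\section{Lagrangian smoothings of cube complexes}\label{smoothing}
Fix $k\in\{3,4\}$ and put $\zeta=e^{2\pi i/k}$. Let $G\subset\C$ be the $1$-skeleton of the regular tiling with unit edges and $k$-valent vertices, that is, the honeycomb or the square grid. Color its vertices alternately black and white. For an edge $e$, let $\delta(e)$ be the vector from its black end to its white end. We position $G$ so that $0$ is a black vertex and each $\delta(e)$ is a power of $\zeta$.

Every cube $e_1\times e_2\times e_3$ of $G^3$ is Lagrangian in $\C^3$. The three factors are always indexed modulo $3$.

\subsection{Corners and fans}
A \emph{corner} is a union of two edges of $G$ meeting at angle $2\pi/k$. Near its vertex it is congruent to $\{c|t|+it\colon t\in\R\}$, where $c=\cot(\pi/k)$.

Choose a smooth radial function $\varphi\geq0$ on $\C$ of integral $1$, supported in the disk of radius $\epsilon\ll1$. Let $h(t)$ be the convolution of $\varphi$ with the function $s+it\mapsto c|t|$. Then $h$ is smooth, even, convex and positive, and $h(t)=c|t|$ for $|t|\geq\epsilon$. The \emph{rounded corner} is the curve $\{h(t)+it\}$. It avoids the vertex. When $k=4$, the roundings of two opposite corners at a vertex are disjoint, since they lie in opposite open half-planes.

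For $n\in\Z/2k$ let $R_n=e^{\pi in/k}\,\R_{\geq0}$, and define
\[
F=\{(\overline{w},z)\in\C^2\colon w\in R_n \text{ and } z\in R_{n\pm1}\text{ for some even }n\}.
\]
This is a cycle of $2k$ quadrants. Along each of its $2k$ creases it is the product of a ray in one factor with a corner in the other. A \emph{fan} is a union of $2k$ squares of $G^2$ at a common vertex which agrees near that vertex with $F$, after a translation and a rotation of each factor.

\begin{lemma}\label{fan}
There is a smooth, properly embedded Lagrangian plane $\widetilde F\subset\C^2$ within distance $O(\epsilon)$ of $F$. It is invariant under the rotations of the factors that preserve $F$. Outside a ball of radius $O(\epsilon)$, it is obtained from $F$ by rounding the corner along each crease.
\end{lemma}
\begin{proof}
The map $q=w+z$ takes the $2k$ quadrants of $F$ linearly onto the $2k$ sectors between consecutive rays $R_n$. It is therefore a homeomorphism $F\to\C$, and we may regard $w$ and $z$ as continuous piecewise linear functions of $q$. On each sector the real derivative $Dw$ is a projection of rank one. Hence $\operatorname{tr}Dw=1$ in the sense of distributions.

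Put $\tilde w=w*\varphi$ and $\tilde z=z*\varphi$. Convolution with $\varphi$ fixes affine functions, so
\[
\tilde w+\tilde z=q,\qquad \operatorname{tr}D\tilde w=1 .
\]
By the first identity, $q\mapsto(\overline{\tilde w(q)},\tilde z(q))$ is a smooth proper embedding. Let $\widetilde F$ be its image. Conjugation reverses area, so the symplectic form pulls back to the area form of $\C$ multiplied by
\[
-\det D\tilde w+\det(I-D\tilde w)=1-\operatorname{tr}D\tilde w=0 .
\]
Thus $\widetilde F$ is Lagrangian. It is $O(\epsilon)$-close to $F$ because $w$ and $z$ are Lipschitz, and it is invariant because $\varphi$ is radial.

On the two sectors adjacent to $R_0$, writing $q=s+it$, we have $z=c|t|+it$ and $w=s-c|t|$. Wherever the $\epsilon$-disk about $q$ stays in these sectors, it follows that $\tilde z=h(t)+it$ and $\tilde w=s-h(t)$. This is the product of a real interval with the rounded corner. The other creases are carried to this one by powers of the symmetry $(w,z)\mapsto e^{\pi i/k}(z,w)$.
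\end{proof}

\subsection{Admissible complexes}
If the coordinates of a vertex $p=(p_1,p_2,p_3)$ of $G^3$ do not all have the same color, there is exactly one $j$ for which $p_{j-1}$ is black and $p_j$ is white.

\begin{definition}\label{admissible}
A nonempty union $\mathcal Y$ of cubes of $G^3$ is \emph{admissible} if, for each vertex $p$, the cubes of $\mathcal Y$ containing $p$ can be partitioned into \emph{sheets} with the following properties.
\begin{itemize}
\item[(i)] If $p_1,p_2,p_3$ have the same color, each sheet is a product of three corners.
\item[(ii)] If $p_{j-1}$ is black and $p_j$ is white, each sheet is the product of a fan in the factors $j-1,j$ with a corner in the factor $j+1$.
\item[(iii)] Two distinct sheets at $p$ share no square, and in some factor they have opposite corners.
\end{itemize}
\end{definition}

For $k=3$, condition (iii) means that there is at most one sheet at each vertex. In either case every square of $\mathcal Y$ lies in exactly two cubes. Let $\widehat{\mathcal Y}$ be obtained from the disjoint union of the cubes by gluing them along their common squares. Its vertex stars are the sheets, so it is a $3$-manifold. When $k=3$ it is just $\mathcal Y$.

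The \emph{Lambert cube} $Q_k$ is the compact hyperbolic polyhedron which is combinatorially a cube, with dihedral angle $\pi/k$ along three pairwise skew edges and $\pi/2$ along the other nine. It exists for every $k\geq3$, for example by Andreev's theorem~\cite{Andreev}; see also~\cite{Kellerhals,HLM}.

\begin{proposition}\label{round}
Let $\mathcal Y$ be admissible and invariant under a lattice $\Lambda\subset\C^3$ of translations preserving the colored graphs. Then every neighborhood of $\mathcal Y/\Lambda$ in $\C^3/\Lambda$ contains a smooth closed embedded Lagrangian $L$ homeomorphic to $\widehat{\mathcal Y}/\Lambda$. This manifold has a hyperbolic metric in which each cube is a copy of $Q_k$.

A product of three orientation-preserving and color-preserving symmetries of $G$ which preserves $\mathcal Y$ and descends to $\C^3/\Lambda$ also preserves $L$, and acts on it by an isometry.
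\end{proposition}
\begin{proof}
For a vertex $v$ of $G$, let $N_v\subset\C$ be the open $\frac1{10}$-neighborhood of the set of points of $G$ within distance $\frac23$ of $v$. Two distinct such sets meet only when their vertices are adjacent, and then only around the middle of the connecting edge. Write $N_p=N_{p_1}\times N_{p_2}\times N_{p_3}$.

Inside $N_p$, round each sheet at $p$ by replacing its corners with rounded corners and its fan, if it has one, with $\widetilde F$. The rounded sheets are smooth embedded Lagrangians, and they are disjoint by (iii). Call their union $L_p$. It is empty if $p\notin\mathcal Y$.

We check that these pieces agree on overlaps. Suppose first that $p$ and $p'$ differ only in the $j$th coordinate, where they are the ends of an edge $e$. Let $S$ be the union of those squares $s$ at $(p_{j+1},p_{j+2})$ for which $e\times s\subset\mathcal Y$. The sheets at $p$ decompose $S$ into fans and products of two corners. By (iii), no two of these share an edge. The decomposition is therefore determined by $S$ alone: two squares belong to the same piece exactly when they are joined by a chain of squares with common edges. By the last assertion of Lemma~\ref{fan}, over the middle of $e$ the set $L_p$ is the product of $e$ with the rounding of $S$. The same description holds for $L_{p'}$. For general $p$ and $p'$, change one coordinate at a time; the set $N_p\cap N_{p'}$ lies in all the intermediate neighborhoods.

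Hence $\bigcup_pL_p$ is a properly embedded Lagrangian in $\C^3$. It is invariant under $\Lambda$ and the stated symmetries, because it depends only on $\mathcal Y$ and $\varphi$. Let $L$ be its quotient by $\Lambda$. The parameters $t$ and $q$ give a homeomorphism from each sheet to its rounding. Over the middle of an edge, two of these homeomorphisms differ by a displacement of size $O(\epsilon)$ along that edge. Interpolating gives an equivariant homeomorphism $\widehat{\mathcal Y}/\Lambda\to L$ which moves points by $O(\epsilon)$.

Now identify each cube with $[0,1]^3$, sending black ends to $0$ and white ends to $1$. The three edges $\{t_{j-1}=0,\ t_j=1\}$ are pairwise skew. By (i) and (ii), each of them lies in $2k$ cubes of $\widehat{\mathcal Y}$, and each of the other nine lies in $4$. Identify $[0,1]^3$ with $Q_k$ so that these three edges have angle $\pi/k$. Adjacent cubes are glued by the identity map of a face of $Q_k$, and the total angle around every edge is $2\pi$. The link of a vertex is then a $2$-sphere with a nonsingular spherical metric, so it is the round sphere. The resulting metric is hyperbolic. The symmetries respect the identifications with $[0,1]^3$, so they are isometries.
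\end{proof}

Since homeomorphic $3$-manifolds are diffeomorphic, each component of $L$ is a hyperbolic Lagrangian.

\subsection{Grading}
Two cubes of $\mathcal Y$ with a common square differ by rotating one of the three edges through $\pm2\pi/k$ about one of its ends.

\begin{lemma}\label{grading}
Suppose that there is a $\Lambda$-invariant integer-valued function $m$ on the cubes of $\mathcal Y$ which decreases by $1$ under every such rotation through $+2\pi/k$. Then $L$ has Maslov class zero. It is oriented by giving each cube $(-1)^m$ times its product orientation.
\end{lemma}
\begin{proof}
Along a rounded corner leading from an edge to its rotation through $+2\pi/k$, the tangent line turns by $2\pi/k-\pi$. So the Lagrangian phase changes by $(\pi-2\pi/k)\,\Delta m$ along a path which crosses the middle of a square. Every loop in $L$ is homotopic to one that passes from cube to cube in this way, and the total change of $m$ along it is zero. The last statement holds because adjacent cubes have opposite product orientations.
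\end{proof}

\section{A hyperbolic Lagrangian from the honeycomb}\label{hex}
\subsection{Construction}
Let $k=3$ and $\theta=1-\zeta$, so that $\Z[\zeta]/\theta=\Z/3$. The black vertices of the honeycomb are the points $\theta u$ and the white vertices are the points $1+\theta u$, for $u\in\Z[\zeta]$. Give each of these the label $u\bmod\theta$. Since $\zeta^n=1-\theta(1+\dots+\zeta^{n-1})$, the white vertex $\theta u+\zeta^n$ has label $u-n$. Thus an edge $e$ with black label $a$ and white label $b$ satisfies
\begin{equation}\label{direction}
\delta(e)=\zeta^{a-b}.
\end{equation}
The labels are invariant under $3\Z[\zeta]$, and the image of $G$ in $E=\C/3\Z[\zeta]$ is the labeled graph $\Gamma=K_{3,3}$. Let $\mathcal Y\subset G^3$ be the preimage of the complex $Y$ of~\eqref{defY}. Its cubes are those with $a_j\neq b_{j-1}$ for all $j$.

\begin{lemma}\label{hexadm}
The complex $\mathcal Y$ is admissible.
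\end{lemma}
\begin{proof}
A vertex $p$ fixes three of the six labels, and the cubes at $p$ correspond to the choices of the other three.

If all the $p_j$ are black, then each $b_j$ may independently take the two values different from $a_{j+1}$. These cubes form a product of three corners. The case where all the $p_j$ are white is the same.

Suppose that $p_{j-1}$ is black and $p_j$ is white. Then $a_{j-1}=a_{j+2}$ and $b_j$ are fixed. So the free label in the factor $j+1$ must avoid one fixed value, which gives a corner. The other free labels are $b=b_{j-1}$ and $a=a_j$, subject only to $a\neq b$. By~\eqref{direction}, after rotating the two factors, the corresponding edges leave $p_{j-1}$ in the direction $\zeta^{-b}$ and leave $p_j$ in the direction $-\zeta^{a}$. In the coordinates $(\overline w,z)$ this says that $w\in R_{2b}$ and $z\in R_{2a+3}$. These rays are consecutive exactly when $a\neq b$, so the six squares form a fan.
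\end{proof}

Let $\Lhex\subset E^3$ be the Lagrangian given by Proposition~\ref{round}. It is homeomorphic to $Y$ and is tiled by $6^3=216$ copies of $Q_3$.

\begin{lemma}\label{hexclass}
The Lagrangian $\Lhex$ is orientable, has Maslov class zero, and is nonzero in $H_3(E^3;\Q)$.
\end{lemma}
\begin{proof}
For a cube of $Y$, define $\sigma_j\in\{\pm1\}$ by $\sigma_j\equiv a_j-b_{j-1}\pmod 3$, and let $m$ be the number of $j$ with $\sigma_j=1$. Rotating an edge through $+2\pi/3$ either raises its black label by $1$ or lowers its white label by $1$. Either way one $\sigma_j$ increases by $1$ modulo $3$. If both cubes lie in $Y$, then $\sigma_j$ changes from $1$ to $-1$. Hence Lemma~\ref{grading} applies.

By~\eqref{direction}, the integral of $\Omega=dz_1\wedge dz_2\wedge dz_3$ over a cube with its product orientation is $\zeta^{\sigma_1+\sigma_2+\sigma_3}=\zeta^{-m}$. Each of the eight sign patterns occurs for $27$ cubes, and $\Lhex$ is homologous to $Y$. Therefore
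\[
\int_{\Lhex}\Omega=27\sum_{m=0}^3\binom3m(-\zeta^{-1})^m=27\,(1-\zeta^{-1})^3\neq0 . \qedhere
\]
\end{proof}

\subsection{Homology}
Let $(s_1,s_2,s_3)\in\Pi=(\Z/3)^3$ act on $Y$ by adding $s_j$ to both $a_j$ and $b_{j-1}$. Translation by $\theta$ raises all labels of $\Gamma$ by $1$. Multiplication by $\zeta^{-1}$ fixes the black labels and raises the white labels by $1$. So $\Pi$ acts on $E^3$ by products of translations and rotations, and it preserves $\Lhex$.

\begin{lemma}\label{homology}
Let $\chi=(\chi_1,\chi_2,\chi_3)$ be a character of $\Pi$. The $\chi$-isotypic part of $H_d(Y;\C)$ has a basis indexed by the $d$-element subsets $S\subset\Z/3$ such that, for every $j$,
\[
\chi_j\neq1\iff\text{exactly one of $j-1$ and $j$ lies in $S$}.
\]
\end{lemma}
\begin{proof}
A cell of $Y$ is specified by a sublist of the six labels which contains at least one of $a_j,b_j$ for each $j$, and in which $a_j\neq b_{j-1}$ whenever both are present. Its dimension is the length of the list minus $3$, and the boundary map deletes labels with the usual signs.

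Let $D_j$ be the augmented chain complex of the hexagon whose edges are the pairs $(b_{j-1},a_j)$ of distinct labels, graded by the number of labels. Up to a shift by $3$, the cellular chain complex of $Y$ is the quotient of $D_1\otimes D_2\otimes D_3$ by the span of the lists which omit both $a_j$ and $b_j$ for some $j$.

Let $P$ be the complex $\C$ in degree $1$, and let $K$ be the acyclic complex $\C\to\C$ in degrees $1$ and $0$. We regard degree $1$ as recording that a label is present. The $\chi_j$-part of $D_j$ has dimension two in degree $2$, one for each value of $\sigma_j$. In degree $1$ it is the sum of two lines, one for each label. In degree $0$ it is a line if $\chi_j=1$ and zero otherwise. In suitable bases, the two maps which delete one label are $(1,1)$ and $(\chi_j(1),\chi_j(-1))$. They are proportional exactly when $\chi_j=1$. Thus the $\chi_j$-part of $D_j$ is
\[
(P\otimes P)\oplus(K\otimes K)\quad\text{if }\chi_j=1,\qquad
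(P\otimes K)\oplus(K\otimes P)\quad\text{if }\chi_j\neq1,
\]
where the two tensor factors belong to $b_{j-1}$ and $a_j$.

Expand the triple tensor product, regroup its six factors in the pairs $(a_j,b_j)$, and pass to the quotient. A pair $P\otimes P$ contributes one class in dimension $1$. A mixed pair is acyclic. A pair $K\otimes K$, with its bottom term removed, is the chain complex of an interval and contributes one class in dimension $0$. The lemma follows on taking $S$ to be the set of $j$ whose pair is $P\otimes P$.
\end{proof}

For $d=0$ only the trivial character occurs, and it occurs once, so $Y$ is connected. The characters in $H_1(Y;\C)$ are those with exactly two nontrivial entries, each occurring once. In particular $b_1(Y)=12$.

\begin{proof}[Proof of Theorem~\ref{example}]
By Proposition~\ref{round} and Lemmas~\ref{hexadm}--\ref{homology}, only the statement about $\pi_1$ remains. Let $v$ be a white vertex and $v'$ a black vertex with different labels. Then $\Gamma\times\{v\}\times\{v'\}\subset Y$, and $\pi_1(\Gamma)\to\pi_1(E)$ is surjective. So the image of $\pi_1(Y)$ contains the fundamental group of the first factor. By cyclic symmetry it contains those of the other two.
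\end{proof}

\begin{remark}
Let $E^\circ$ be the complement in $E$ of the three centers of hexagons. By averaging, the symplectic form of $(E^\circ)^3$ has a $\Pi$-invariant primitive. Since $H^1(Y;\C)^\Pi=0$, the Lagrangian $\Lhex$ is exact in this product of three affine curves.
\end{remark}

\section{Abelian threefolds and products of curves}\label{abelian}
Write $\omega_0$ for the flat symplectic form of $E$ or of $E^3$.

\begin{proof}[Proof of Theorem~\ref{main}]
The polarization $\omega$ is a symplectic form on the rational vector space $H_1(A;\Q)$, and a positive multiple of $\omega_0$ is one on $H_1(E^3;\Q)$. Any two symplectic vector spaces of the same dimension over $\Q$ are isomorphic. Multiplying an isomorphism by a sufficiently divisible integer gives a real-linear finite covering
\[
f\colon A\to E^3,\qquad f^*\omega_0=\lambda\omega\ \text{ for some }\lambda>0,
\]
whose degree can be made as large as we like.

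The preimage $L=f^{-1}(\Lhex)$ is a closed embedded Lagrangian. It is connected because $\pi_1(\Lhex)$ surjects onto $\pi_1(E^3)$. Being a finite cover of $\Lhex$, it is orientable and hyperbolic, of volume $216\deg(f)\operatorname{vol}(Q_3)$. Its Gauss map to the Lagrangian Grassmannian is pulled back from that of $\Lhex$, up to a fixed linear map, so its Maslov class vanishes. Finally $f_*[L]=\deg(f)[\Lhex]\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
If some $C_j$ is a sphere, the product is a uniruled K\"ahler manifold and the theorem of Viterbo and Eliashberg applies.

Otherwise, let $E'\subset E$ be the complement of a small open disk about the center of a hexagon, so that $\Lhex\subset(E')^3$. The one-holed torus $E'$ has an orientation-preserving embedding in each $C_j$. For small $\lambda>0$, the form $\lambda\omega_0$ on $E'$ extends to an area form on $C_j$ with the given total area. By Moser's theorem, $(E',\lambda\omega_0)$ therefore embeds symplectically in each $C_j$. The image of $\Lhex$ under the product of these embeddings is a hyperbolic Lagrangian.
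\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Suppose that a nonzero class in $H^1(A;\Q)$ vanishes on $L$. Choose rational linear Darboux coordinates $x_1,y_1,\dots,x_3,y_3$ in which this class is $dy_3$. For a suitable integer $N$, the torus $\R^6/N\Z^6$ in these coordinates is a finite cover of $A$. Let $L'$ be a component of the preimage of $L$. It is hyperbolic, and $y_3$ lifts to a real function on it. Thus $L'$ lifts to a compact embedded Lagrangian in $T^4\times(S^1\times\R)$. It therefore embeds in $T^4\times\mathbb{P}^1$ when the last factor has large area. This contradicts the theorem of Viterbo and Eliashberg.

For the example, let $\Delta\subset\Pi$ be generated by $(1,1,1)$. This element acts on $E^3$ as translation by $(\theta,\theta,\theta)$. So $A=E^3/\Delta$ is an abelian threefold, polarized by a multiple of $\omega_0$, and $L=\Lhex/\Delta$ is a hyperbolic Lagrangian in it. Of the twelve characters in $H_1(Y;\C)$, exactly six are trivial on $\Delta$. Hence $b_1(L)=6$, and the surjection $H_1(L;\Q)\to H_1(A;\Q)$ is an isomorphism.
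\end{proof}

\section{A dodecahedral Lagrangian and Kummer constructions}\label{dod}
\subsection{Construction}
Now let $k=4$. The vertices of $G$ are the Gaussian integers $x+iy$, and such a vertex is black when $x+y$ is even. For an edge $e$, let $\alpha(e)$ and $\beta(e)$ be the values of $(-1)^x$ at its black and white ends. For a cube $e_1\times e_2\times e_3$ define
\[
\sigma_j=\beta(e_{j-1})\,\alpha(e_j),\qquad m=\#\{j\colon\sigma_j=1\},\qquad
\Phi=i^m\,\delta(e_1)\delta(e_2)\delta(e_3).
\]
An edge is horizontal exactly when $\alpha(e)\neq\beta(e)$, so $\delta(e)^2=-\alpha(e)\beta(e)$. It follows that $\Phi^2=-(-1)^m\sigma_1\sigma_2\sigma_3=1$. Let $\mathcal Y'$ be the union of the cubes with $\Phi=1$. It is invariant under $(2\Z[i])^3$.

\begin{lemma}\label{dodadm}
The complex $\mathcal Y'$ is admissible, and $m$ satisfies the hypothesis of Lemma~\ref{grading}.
\end{lemma}
\begin{proof}
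Index the cubes at a vertex $p$ by $(n_1,n_2,n_3)\in(\Z/4)^3$, where $\delta(e_j)=i^{n_j}$. A quarter turn of an edge about one end reverses the sign $(-1)^x$ at the other end.

We use the following observation. Let $\sigma(n)$ be one of the functions $\pm(-1)^n$ on $\Z/4$. Put $g(n)=i^{n+1}$ if $\sigma(n)=1$, and $g(n)=i^n$ otherwise. If $\sigma(r)=1$, then
\[
g(r)=g(r+1)=-g(r+2)=-g(r+3).
\]
So the two level sets of $g$ are opposite pairs of consecutive residues, and within each pair $\sigma$ changes from $1$ to $-1$.

If $p_1,p_2,p_3$ have the same color, each sign $\sigma_j$ depends on a different one of the indices. Then $\Phi=g_1(n_1)g_2(n_2)g_3(n_3)$ for functions of the above form. Thus $\{\Phi=1\}$ consists of four products of corners. Any two of them have opposite corners in two factors, and so share no square.

If $p_{j-1}$ is black and $p_j$ is white, then $\sigma_j=\pm(-1)^{n_{j-1}+n_j}$. One of the other two signs is $\pm(-1)^{n_{j+1}}$, and the last is constant. Hence $\Phi$ is a constant multiple of $g(n_{j-1}+n_j)\,g'(n_{j+1})$. In the factors $j-1$ and $j$ we have $w\in i^{-n_{j-1}}\R_{\geq0}$ and $z\in-i^{n_j}\R_{\geq0}$. After a rotation of $z$, the condition $n_{j-1}+n_j\in\{r,r+1\}$ says that these rays make an angle $\pm\pi/4$, so it defines a fan. Thus $\{\Phi=1\}$ consists of two products of a fan with a corner. The corners are opposite and the fans have no common square, which gives (iii).

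In both cases the assertion about $m$ is the last part of the observation.
\end{proof}

\subsection{Quotients}
Let $\Ldod\subset(\C/2\Z[i])^3$ be the rounding of $\mathcal Y'$.

\begin{proof}[Proof of Theorem~\ref{kummer}]
By Proposition~\ref{round} and Lemmas~\ref{grading} and~\ref{dodadm}, each component of $\Ldod$ is a hyperbolic Lagrangian of Maslov class zero, tiled by copies of $Q_4$. Three mutually perpendicular planes of symmetry cut the regular right-angled dodecahedron into eight copies of $Q_4$. The eight cubes of a sheet at a vertex with three black coordinates therefore form such a dodecahedron. Every cube has exactly one such vertex, so these dodecahedra tile $\Ldod$.

Next let $E_i=\C/4\Z[i]$, and let $L\subset E_i^3$ be the preimage of $\Ldod$. The involution $\iota(z_1,z_2,z_3)=(z_1,-z_2,-z_3)$ preserves $\alpha$, $\beta$ and $\Phi$, so it preserves $L$. At a fixed point of $\iota$, both $z_2$ and $z_3$ lie in $2\Z[i]$ and so are black vertices. If $p_2$ and $p_3$ are black, every sheet at $p$ has a corner in the second factor, and the rounded corner avoids $p_2$. Hence $\iota$ acts freely on $L$. Each component of $L/\iota$ is thus a hyperbolic Lagrangian in the smooth locus of $E_i\times(E_i^2/{\pm1})$.

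Finally, the element $(0,1,2)\in\Pi$ acts on the $j$th factor of $E^3$ with linear part $\zeta^{s_j-s_{j+1}}=\zeta^{-1}$. The quotient is the orbifold whose crepant resolution is Beauville's threefold~\cite{Beauville}. In the second factor this element changes every label, so its fixed points there are centers of hexagons. It therefore acts freely on $\Lhex$, and the quotient is a hyperbolic Lagrangian in the smooth locus.

In both cases the crepant resolution carries K\"ahler forms which equal the flat form outside any given neighborhood of the exceptional set. Its holomorphic volume form is induced by $\Omega$. Our quotients are therefore Lagrangian in the resolutions. Their Maslov classes vanish because they vanish on finite covers.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abrams} A.~Abrams. \emph{Configuration spaces and braid groups of graphs}. PhD thesis, University of California, Berkeley, 2000.

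\bibitem{Andreev} E.~M. Andreev. On convex polyhedra in Loba\v{c}evski\u{\i} spaces. \emph{Math. USSR-Sb.}, 10:413--440, 1970.

\bibitem{Beauville} A.~Beauville. Some remarks on K\"ahler manifolds with $c_1=0$. In \emph{Classification of algebraic and analytic manifolds}, Progr. Math. 39, pages 1--26. Birkh\"auser, 1983.

\bibitem{Brady} N.~Brady. Branched coverings of cubical complexes and subgroups of hyperbolic groups. \emph{J. London Math. Soc.}, 60:461--480, 1999.

\bibitem{EGH} Y.~Eliashberg, A.~Givental, and H.~Hofer. Introduction to symplectic field theory. \emph{Geom. Funct. Anal.}, Special Volume, Part II:560--673, 2000.

\bibitem{Haney} S.~Haney. Cusped hyperbolic Lagrangians as mirrors to lines in three-space. arXiv:2402.03296.

\bibitem{Haney2} S.~Haney. Open enumerative mirror symmetry for lines in the mirror quintic. arXiv:2411.07894.

\bibitem{HLM} H.~M. Hilden, M.~T. Lozano, and J.~M. Montesinos-Amilibia. On the Borromean orbifolds: geometry and arithmetic. In \emph{Topology '90}, pages 133--167. de Gruyter, 1992.

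\bibitem{Kellerhals} R.~Kellerhals. On the volume of hyperbolic polyhedra. \emph{Math. Ann.}, 285:541--569, 1989.

\bibitem{MakRuddat} C.~Y. Mak and H.~Ruddat. Tropically constructed Lagrangians in mirror quintic threefolds. \emph{Forum Math. Sigma}, 8:e58, 2020.

\bibitem{Mikhalkin} G.~Mikhalkin. Examples of tropical-to-Lagrangian correspondence. \emph{Eur. J. Math.}, 5:1033--1066, 2019.

\bibitem{Walcher} J.~Walcher. Arithmetic of A- and B-branes. Lecture on joint work with H.~Jockers and D.~Morrison, \emph{Geometry and Strings}, Schloss Ringberg, July 2018.
\end{thebibliography}

\end{document}
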